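\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{corA}{Corollary \ref{cor:knot}}
\newtheorem*{thmB}{Theorem \ref{thm:infect}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bl}{\mathcal{B}\ell}

\begin{document}

\title[Infecting Curves of Infinite Depth]{Infecting Curves of Infinite Depth and the Derived Series of Knot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

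\begin{abstract}
Obstructions to knot concordance have been found at every finite stage of the derived series, by infecting ribbon knots along curves of greater and greater depth. We show that the series has no further stages. For every knot group and every ribbon disk group, the intersection of the finite terms of the derived series is perfect. The same holds for the fundamental group of any finite $2$-complex with $H_2=0$ and $H_1$ torsion-free. Strebel proved in 1974 that the derived length of such a group is $0$, $1$, $2$ or a limit ordinal, and our result says that the limit ordinal can only be $\omega$. We deduce that the transfinite extension of the Cochran--Orr--Teichner filtration collapses for solutions of ribbon type. We also find the exact position in this filtration of a large class of infections of an arbitrary ribbon knot. It is given by the depth of the infecting curves, whether finite or infinite.
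\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A knot in $S^3$ is \emph{slice} if it bounds a smooth disk in $B^4$, and \emph{topologically slice} if it bounds a locally flat one. Knots modulo slice knots form the concordance group $\mathcal{C}$. Much of what is known about topological sliceness is organized by the \emph{solvable filtration}
\[
\dots\subset \F_{n+1}\subset\F_{n.5}\subset\F_n\subset\dots\subset\F_{0.5}\subset\F_0\subset\mathcal{C}
\]
of Cochran, Orr and Teichner \cite{COT1}. Topologically slice knots lie in every term. A basic open question is whether $\bigcap_n\F_n$ contains anything else.

The standard way to build knots deep in this filtration is \emph{infection}. One takes a ribbon knot $R$, an unknotted curve $\eta$ having linking number zero with $R$, and a knot $J$, and forms the satellite $R(\eta;J)$. Let $\pi$ be the fundamental group of the exterior of a ribbon disk for $R$. If $\eta$ lies in the term $\pi^{(n)}$ of the derived series and $J$ has Arf invariant zero, then $R(\eta;J)\in\F_n$. To prove that this knot is not slice, one uses Blanchfield duality to show that $\eta$ survives one step further, and then computes a von Neumann $\rho$-invariant. This method, with one curve or several, was developed in \cite{COT2,CT,CoK,CHL1,CHL2}. Franklin \cite{F} singled out the role of the curve. She showed that, with $R$ and $J$ fixed, curves with different Blanchfield self-linking can give different concordance classes. Cha and Kim \cite{CK} used the same self-linking to study iterated satellites.

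In all of this work the curves have finite depth in the derived series. The series continues through the ordinals, with $\pi^{(\omega)}=\bigcap_n\pi^{(n)}$ and $\pi^{(\omega+1)}=[\pi^{(\omega)},\pi^{(\omega)}]$. Infection along a curve in $\pi^{(\omega)}\smallsetminus\pi^{(\omega+1)}$ would give knots lying in every $\F_n$, together with a natural place to look for an obstruction to slicing them. For the lower central series this idea works: $3$-manifold groups can have length greater than $\omega$ \cite{CO}, and the transfinite terms carry invariants of homology cobordism \cite{ChO}.

Our main theorem (Theorem \ref{thm:main}) shows that no such curve exists. Its simplest case is the following.

\begin{corA}
Let $G$ be the fundamental group of the exterior of a knot in $S^3$, or of a ribbon disk in $B^4$. Then $G^{(\omega)}$ is perfect. The derived series of a knot group has length $1$ if the Alexander polynomial is trivial, and length exactly $\omega$ otherwise.
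\end{corA}

Here the \emph{length} is the least ordinal at which the series stabilizes. In particular, a knot group is residually solvable if and only if it has no nontrivial perfect subgroup.

Strebel \cite{Str} proved that for these groups the length is $0$, $1$, $2$ or a limit ordinal, and Cochran \cite{C} proved that it is infinite for a knot with nontrivial Alexander polynomial. Neither result gives an upper bound. The closest upper bound that we know is due to Linton \cite{L}, who showed that the rational derived series of a one-relator group stabilizes by $\omega$. The torsion-free derived series of \cite{CH} also stabilizes by $\omega$, but for a knot group it already stops at the commutator subgroup.

One can define $\alpha$-solvable knots for every ordinal $\alpha$ (Definition \ref{def:solv}). Combining our main theorem with Blanchfield duality, we locate a large class of infections exactly in this extended filtration. The \emph{depth} of a curve is the largest $n$ for which it lies in $\pi^{(n)}$, and is $\infty$ if the curve lies in $\pi^{(\omega)}$. A link of infecting curves is \emph{full} if its normal closure in the group of the zero surgery on $R$ contains the kernel of the map to $\pi$. Any link that includes a small circle around each band of the ribbon disk is full. Below, $C_R$ is the Cheeger--Gromov constant of $R$ and $\rho_0$ is the integral of the Levine--Tristram signature function.

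\begin{thmB}
Let $(\eta_1,\dots,\eta_k)$ be a full infecting link for a ribbon disk of $R$, and let $d$ be the least depth of its components. Let $J_1,\dots,J_k$ have Arf invariant zero and $\rho_0(J_i)>C_R$, and put $K=R(\eta_1,\dots,\eta_k;J_1,\dots,J_k)$.
\begin{enumerate}
\item If $d$ is finite, then $K\in\F_d$ and $K\notin\F_{d.5}$.
\item If $d=\infty$, then $K$ is $\alpha$-solvable for every ordinal $\alpha$.
\end{enumerate}
\end{thmB}

We do not decide whether every knot in $\bigcap_n\F_n$ is topologically slice. We do not even know this for the knots in case (2), where it is a surgery problem over groups that in general lie outside the range of \cite{FQ}. What we show is that going deeper in the derived series of a ribbon group cannot settle the question.

The main theorem concerns finite $2$-complexes with $H_2=0$. It is not formal, and the next two examples show that both hypotheses are needed. In both, $F$ is the free group on $a$ and $b$.

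\begin{example}\label{ex:A5}
Let $F$ act on $B=\{x\in\Z^5:\sum x_i=0\}$ through an epimorphism onto $A_5$, and put $G=B\rtimes F$. This group is finitely presented. The generators $e_i-e_j$ of $B$ form one orbit, and $(e_1-e_2)+(e_2-e_3)=e_1-e_3$, so the coinvariants of $B$ vanish. Each $F^{(n)}$ maps onto $A_5$, and hence $G^{(n)}=B\rtimes F^{(n)}$. Thus $G^{(\omega)}=B\cong\Z^4$, which is not perfect.
\end{example}

\begin{example}\label{ex:infinite}
Choose $1\neq u_i\in F^{(i)}$ for each $i\geq0$, and let
\[
G=\langle a,b,c_0,c_1,\ldots\mid c_i=[u_i,c_{i+1}],\ i\geq 0\rangle .
\]
The presentation complex is infinite, with $H_1=\Z^2$ and $H_2=0$. For $j\geq i$ the element $c_i$ lies in the normal closure of $u_j$, so $c_i\in G^{(\omega)}$. Since $F^{(\omega)}=1$, the group $G^{(\omega)}$ is the normal closure of the $c_i$. Its abelianization is the $\Z F$-module with relations $c_i=(u_i-1)c_{i+1}$. This is a direct limit of injections $\Z F\to\Z F$, so it is not zero.
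\end{example}

The idea of the proof is as follows. A curve in $G^{(\omega)}$ bounds a unique $2$-chain in each derived cover, and we must show that these chains do not grow without bound. Their coefficients are obtained from one fixed matrix by Gaussian elimination, so they are the values of fixed noncommutative rational expressions. We prove that a rational expression whose value has no denominator in any of the solvable quotients is itself an element of the group ring.

Section \ref{sec:background} collects definitions and the results that we quote. Section \ref{sec:main} states the main theorems and proves them, apart from two lemmas which are established in Section \ref{sec:lemmas}. Section \ref{sec:example} works out the case of the square knot. Section \ref{sec:general} shows what remains true without the hypothesis on $H_2$, in particular for slice disks that need not be ribbon.

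\section{Background}\label{sec:background}

\subsection{The derived series and the solvable filtration}
For a group $G$, put $G^{(0)}=G$ and $G^{(\alpha+1)}=[G^{(\alpha)},G^{(\alpha)}]$, and take intersections at limit ordinals. The \emph{rational derived series} is given by
\[
G_r^{(0)}=G,\qquad G_r^{(n+1)}=\ker\big(G_r^{(n)}\to H_1(G_r^{(n)};\Q)\big),\qquad G_r^{(\omega)}=\textstyle\bigcap_n G_r^{(n)}.
\]
We have $G^{(n)}\subset G_r^{(n)}$, and each $G_r^{(n)}/G_r^{(n+1)}$ is torsion-free abelian. So $G/G_r^{(n)}$ is poly-torsion-free-abelian (PTFA). We write $M_K$ for the zero surgery on a knot $K$.

\begin{definition}\label{def:solv}
Let $\alpha$ be an ordinal. An \emph{$\alpha$-solution} for $K$ is a compact connected smooth spin $4$-manifold $W$ with $\partial W=M_K$ satisfying the following conditions.
\begin{enumerate}
\item The map $H_1(M_K)\to H_1(W)$ is an isomorphism.
\item The group $H_2(W)$ has a basis $L_1,D_1,\dots,L_s,D_s$ of closed connected embedded surfaces with trivial normal bundles. The only intersections among them are single transverse points $L_i\cap D_i$.
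\item The fundamental groups of these surfaces map into $\pi_1(W)^{(\alpha)}$.
\end{enumerate}
A knot with an $\alpha$-solution is \emph{$\alpha$-solvable}. For finite $n$, an \emph{$n.5$-solution} is an $n$-solution in which each $\pi_1(L_i)$ maps into $\pi_1(W)^{(n+1)}$.
\end{definition}

For finite indices this is the definition of \cite{COT1} in the form given in \cite{CHL2}, and it defines the subgroups $\F_n$ and $\F_{n.5}$. We say that a solution is \emph{of ribbon type} if $\pi_1(M_K)\to\pi_1(W)$ is onto.

Let $V$ be the exterior of a ribbon disk for $R$, and let $\pi=\pi_1(V)$. We use two standard descriptions of $V$. It is homotopy equivalent to a finite $2$-complex with the homology of a circle. It is also built from $M_R\times[0,1]$ by attaching $2$-handles along small circles around the bands, followed by handles of higher index. So $\pi_1(M_R)\to\pi$ is onto, and its kernel is normally generated by these \emph{band circles}.

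\subsection{Infection and von Neumann $\rho$-invariants}
An \emph{infecting link} for $R$ is a trivial link $(\eta_1,\dots,\eta_k)$, disjoint from $R$, whose components have linking number zero with $R$. Given knots $J_i$, replace a tubular neighborhood of each $\eta_i$ by the exterior $E(J_i)$, interchanging meridians and longitudes. The ambient manifold is again $S^3$, and $R$ becomes a knot
\[
K=R(\eta_1,\dots,\eta_k;J_1,\dots,J_k).
\]
We also write $\eta_i$ for its longitude in $M_K$. This curve is a meridian of $J_i$, so it normally generates $\pi_1(E(J_i))$.

Each $E(J_i)$ maps to a solid torus by a homology equivalence which is a homeomorphism on the boundary. These maps give a degree one \emph{collapse map} $f\colon M_K\to M_R$. It is onto on fundamental groups, and its kernel is normally generated by the commutator subgroups of the groups $\pi_1(E(J_i))$.

To a closed oriented $3$-manifold $M$ and a homomorphism $\phi$ from $\pi_1(M)$ to a group, Cheeger and Gromov associate a real number $\rho(M,\phi)$. We need three of its properties.

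\begin{proposition}\label{prop:rho}
Let $\Gamma$ be a PTFA group.
\begin{enumerate}
\item \cite{ChGr} There is a constant $C_R$, depending only on $R$, such that $|\rho(M_R,\phi)|<C_R$ for all $\phi$.
\item \cite[Theorem 4.2]{COT1} If $\Gamma^{(n+1)}=1$ and $\phi\colon\pi_1(M_K)\to\Gamma$ extends over an $n.5$-solution, then $\rho(M_K,\phi)=0$.
\item \cite[Lemma 2.3]{CHL1} Let $K$ be an infection as above. Suppose that $\phi\colon\pi_1(M_K)\to\Gamma$ has abelian image on each $\pi_1(E(J_i))$, so that $\phi=\phi'\circ f_*$. Then
\[
\rho(M_K,\phi)=\rho(M_R,\phi')+\sum_{\phi(\eta_i)\neq1}\rho_0(J_i).
\]
\end{enumerate}
\end{proposition}

\subsection{Higher-order Alexander modules and Blanchfield forms}
Chains are row vectors, and boundary maps are given by right multiplication by matrices. If $Y$ is connected and $\Gamma=\pi_1(Y)/N$, then $H_1(Y;\Z\Gamma)=H_1(N)$. For a PTFA group $\Gamma$, the ring $\Q\Gamma$ is a left and right Ore domain \cite[Proposition 2.5]{COT1}. We write $\cK(\Gamma)$ for its skew field of fractions, and $\varepsilon$ for the augmentation of any group ring.

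\begin{proposition}[Strebel \cite{Str}]\label{prop:strebel}
Let $\Gamma$ be PTFA, let $\Bbbk$ be $\Q$ or $\mathbb{F}_p$, and let $A$ be a matrix over $\Bbbk\Gamma$. If the rows of $\varepsilon(A)$ are linearly independent over $\Bbbk$, then the rows of $A$ are linearly independent over $\Bbbk\Gamma$.
\end{proposition}

When $\Bbbk=\Q$, clearing denominators shows that the rows are also independent over $\cK(\Gamma)$.

Let $M=M_K$ and let $\pi_1(M)\to\Gamma$ be a nontrivial homomorphism to a PTFA group. Put $\cR=\Q\Gamma$ and $\cK=\cK(\Gamma)$. Then $M$ is acyclic with coefficients in $\cK$ \cite[Section 2]{COT1}. Poincar\'e duality and the Bockstein map therefore give isomorphisms
\[
H_1(M;\cR)\cong H^2(M;\cR)\cong H^1(M;\cK/\cR),
\]
which we denote by $y\mapsto u_y$. The \emph{Blanchfield form} is $\bl(y,x)=u_y(x)\in\cK/\cR$.

\begin{proposition}[{\cite[Theorem 7.15]{CHL2}, compare \cite[Theorem 4.4]{COT1}}]\label{prop:iso}
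Suppose that $\Gamma^{(n)}=1$ and that the homomorphism to $\Gamma$ extends over an $n$-solution $W$. Then $\bl(y,x)=0$ whenever $x$ and $y$ both lie in the kernel of $H_1(M;\cR)\to H_1(W;\cR)$.
\end{proposition}

\section{The Main Theorems}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $Y$ be either
\begin{enumerate}
\item a finite connected $2$-complex with $H_2(Y)=0$ and $H_1(Y)$ torsion-free, or
\item an $\omega$-solution of ribbon type for a knot.
\end{enumerate}
Let $G=\pi_1(Y)$. Then $G^{(n)}=G^{(n)}_r$ for all finite $n$, and $G^{(\omega)}$ is perfect.
\end{theorem}

In case (1) the first assertion is due to Strebel. We give the consequences of the theorem before turning to its proof.

\begin{corollary}\label{cor:knot}
Let $G$ be the fundamental group of the exterior of a knot in $S^3$, or of a ribbon disk in $B^4$. Then $G^{(\omega)}$ is perfect. The derived series of a knot group has length $1$ if the Alexander polynomial is trivial, and length exactly $\omega$ otherwise.
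\end{corollary}

\begin{proof}
Both exteriors are homotopy equivalent to finite $2$-complexes with the homology of a circle. If the Alexander polynomial is trivial, then $G^{(1)}$ is perfect. Otherwise $G^{(n)}\neq G^{(n+1)}$ for every finite $n$, by \cite{C}.
\end{proof}

\begin{corollary}\label{cor:collapse}
An $\omega$-solution of ribbon type is an $\alpha$-solution for every ordinal $\alpha$.
\end{corollary}

\begin{proof}
A perfect subgroup is contained in every term of the transfinite derived series.
\end{proof}

A knot in $\bigcap_n\F_n$ might need a different solution for each $n$, and these solutions need not be of ribbon type. For the knots in the next theorem, neither difficulty arises.

\begin{theorem}\label{thm:infect}
Let $(\eta_1,\dots,\eta_k)$ be a full infecting link for a ribbon disk of $R$, and let $d$ be the least depth of its components. Let $J_1,\dots,J_k$ have Arf invariant zero and $\rho_0(J_i)>C_R$, and put $K=R(\eta_1,\dots,\eta_k;J_1,\dots,J_k)$.
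\begin{enumerate}
\item If $d$ is finite, then $K\in\F_d$ and $K\notin\F_{d.5}$.
\item If $d=\infty$, then $K$ is $\alpha$-solvable for every ordinal $\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $V$ be the exterior of the ribbon disk and let $\pi=\pi_1(V)$. We first build a solution, as in \cite{COT2}.

Since $J_i$ has Arf invariant zero, it has a $0$-solution \cite{COT1}. Spin surgery on finitely many circles normally generating the commutator subgroup gives a manifold $W_i$ with $\pi_1(W_i)=\Z$. Its intersection form is even and unimodular of signature zero, hence hyperbolic. After excess intersections between the surfaces of a hyperbolic basis are tubed away, $W_i$ is again a $0$-solution.

Glue each $W_i$ to $V$, identifying the surgery solid torus in $M_{J_i}$ with a neighborhood of $\eta_i$ in $M_R$. The resulting manifold $X$ has boundary $M_K$. The core of each solid torus generates $\pi_1(W_i)$, so $\pi_1(X)=\pi$ and $H_2(X)=\bigoplus_iH_2(W_i)$. The manifold $X$ is spin, because its form is even and $H_1(X)=\Z$. The surfaces in $W_i$ have fundamental groups mapping into the cyclic group generated by $\eta_i$. Thus $X$ is an $\alpha$-solution whenever all the $\eta_i$ lie in $\pi^{(\alpha)}$. For finite $d$ this gives $K\in\F_d$. For $d=\infty$ it gives (2), by Corollary \ref{cor:knot}.

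Now let $d$ be finite, and suppose that $W$ is a $d.5$-solution for $K$. Put $\Lambda=\pi_1(W)$. We claim that every $\eta_i$ lies in $\Lambda_r^{(d+1)}$. If not, let $j\leq d$ be the largest index such that all the $\eta_i$ lie in $\Lambda_r^{(j)}$, and consider
\[
\phi\colon\pi_1(M_K)\to\Lambda/\Lambda_r^{(j+1)}.
\]
Each $\pi_1(E(J_i))$ maps into the abelian group $\Lambda_r^{(j)}/\Lambda_r^{(j+1)}$, and $\phi(\eta_i)\neq1$ for at least one $i$. Proposition \ref{prop:rho} then gives the contradiction
\[
0=\rho(M_K,\phi)=\rho(M_R,\phi')+\sum_{\phi(\eta_i)\neq1}\rho_0(J_i)>0 .
\]
This proves the claim.

It follows that $\pi_1(M_K)\to\Lambda/\Lambda_r^{(d+1)}$ kills each $\pi_1(E(J_i))$, and so factors through $\pi_1(M_R)$. Because the link is full, it factors further through a homomorphism
\[
\psi\colon\pi\to\Lambda/\Lambda_r^{(d+1)}
\]
with $\psi(\eta_i)=1$ for all $i$. Lemma \ref{lem:inject}, proved in the next section, says that the kernel of such a homomorphism is exactly $\pi^{(d+1)}$. This is impossible, since some $\eta_i$ has depth $d$.
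\end{proof}

For the proof of Theorem \ref{thm:main}, call a group $\Gamma$ \emph{filtered} if it is given with normal subgroups
\[
\Gamma=N_0\supset N_1\supset N_2\supset\cdots
\]
such that $\bigcap_nN_n=1$ and each $N_n/N_{n+1}$ is torsion-free abelian. We write $\Gamma_n=\Gamma/N_n$, which is a PTFA group. The key step is the following lemma, also proved in the next section.

\medskip
\noindent\textbf{Lemma \ref{lem:rows}.} {\itshape Let $\Gamma$ be filtered, and let $A$ be a finite matrix over $\Q\Gamma$ such that $\varepsilon(A)$ has linearly independent rows. Let $z$ be a row vector over $\Q\Gamma$. If the image of $z$ lies in the row span of $A$ over $\Q\Gamma_n$ for every $n$, then $z$ lies in the row span of $A$ over $\Q\Gamma$.}
\medskip

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Gamma=G/G_r^{(\omega)}$, filtered so that $\Gamma_n=G/G_r^{(n)}$.

\smallskip
\emph{Step 1. There is a complex $F_2\xrightarrow{A}F_1\to F_0$ of finitely generated free $\Z\Gamma$-modules which computes $H_1(Y;B)$, naturally in the $\Z\Gamma$-module $B$, and for which $\varepsilon(A)$ has independent rows over $\Q$ and over every $\mathbb{F}_p$.}

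In case (1) the cellular chain complex will do, since $H_2(Y;\Bbbk)=0$ for every field $\Bbbk$.

In case (2), let $C_*$ be the cellular chain complex of the universal cover. Since $\pi_1(\partial Y)\to G$ is onto, $H^i(Y;B)\cong H_{4-i}(Y,\partial Y;B)=0$ for $i\geq3$ and every $\Z G$-module $B$. Taking $B=C_4$ and then $B=C_3/\partial C_4$ shows that $C_4\to C_3$ and $C_3/\partial C_4\to C_2$ are split injections. So $C_*$ is chain equivalent to $C_2/\partial C_3\to C_1\to C_0$, whose first term is finitely generated and stably free. Tensor this complex with $\Z\Gamma$, and call its first term $P$.

The surfaces $L_i$ and $D_i$ lift to the $\Gamma$-cover, because $G^{(\omega)}\subset G_r^{(\omega)}$. They give $2s$ cycles in $P$. Equivariant intersection with each lift is evaluation of a class in $H^2(Y;\Z\Gamma)$, so it is given by a homomorphism $P\to\Z\Gamma$. The intersection matrix of the lifts is invertible by Definition \ref{def:solv}(2). Hence
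\[
P=(\Z\Gamma)^{2s}\oplus P',
\]
and the boundary map vanishes on the first summand. For every field $\Bbbk$ the space $H_2(Y;\Bbbk)$ has dimension $2s$, so the boundary map is injective on $\Bbbk\otimes_{\Z\Gamma}P'$. Discard the summand $(\Z\Gamma)^{2s}$. The module $P'$ is stably free, and we make it free by adding the same free module in degrees $2$ and $1$, with the identity as boundary map. This gives the required complex.

\smallskip
\emph{Step 2. The groups $H_1(Y;\Z\Gamma_n)$ and $H_1(Y;\Z\Gamma)$ have no $\Z$-torsion.}

By Proposition \ref{prop:strebel}, the rows of $A$ are independent over each $\mathbb{F}_p\Gamma_n$. They are then independent over $\mathbb{F}_p\Gamma$, since a nonzero vector has nonzero image over some $\mathbb{F}_p\Gamma_n$. So if $pz=rA$ over $\Z\Gamma_n$ or $\Z\Gamma$, then $r$ is divisible by $p$ and $z$ is a boundary.

In particular $H_1(G_r^{(n)})=H_1(Y;\Z\Gamma_n)$ is torsion-free. By induction, $G_r^{(n)}=G^{(n)}$ for all finite $n$, and therefore $G_r^{(\omega)}=G^{(\omega)}$.

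\smallskip
\emph{Step 3. The group $H_1(G^{(\omega)})=H_1(Y;\Z\Gamma)$ is zero.}

Let $z\in F_1$ be a cycle, representing the class of an element $g\in G^{(\omega)}$. Its image in $H_1(Y;\Z\Gamma_n)=G^{(n)}/G^{(n+1)}$ is again the class of $g$, which is zero. So $z$ lies in the row span of $A$ over every $\Q\Gamma_n$. By Lemma \ref{lem:rows} it lies in the row span over $\Q\Gamma$. Thus a positive integer multiple of $z$ is a boundary, and by Step 2 so is $z$.
\end{proof}

\section{Denominators and Duality}\label{sec:lemmas}

It remains to prove Lemmas \ref{lem:rows} and \ref{lem:inject}. For the first, we expand rational expressions in Laurent series over smaller and smaller subgroups. Induction of this kind goes back to Hughes, and was developed in \cite{DHS,JL}. Ultraproducts of skew fields are used to approximate group rings in \cite{JZ}. We need no results from these papers.

Fix a filtered group $\Gamma$ and a nonprincipal ultrafilter on $\mathbb{N}$. The phrase ``almost all $n$'' refers to this ultrafilter. For a subgroup $H\leq\Gamma$, let $H_n$ be its image in $\Gamma_n$. This is a PTFA group, and $\cK(H_n)\subset\cK(\Gamma_n)$. Define
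\[
\cO(H)=\Big(\prod_n\Q H_n\Big)\Big/\!\sim\quad\subset\quad\cU(H)=\Big(\prod_n\cK(H_n)\Big)\Big/\!\sim,
\]
where two sequences are equivalent if they agree for almost all $n$. Then $\cU(H)$ is a skew subfield of $\cU(\Gamma)$. The diagonal map embeds $\Q H$ in $\cO(H)$, because $\bigcap_nN_n=1$. We have
\begin{equation}\label{eq:sub}
\cU(H)\cap\cO(\Gamma)=\cO(H).
\end{equation}
Indeed, suppose that $r\in\Q\Gamma_n$ and $pr=q$, with $p,q\in\Q H_n$ and $p\neq0$. The component of $r$ on any coset $H_ng\neq H_n$ is annihilated by $p$, so it is zero.

Let $\cD$ be the smallest skew subfield of $\cU(\Gamma)$ containing $\Q\Gamma$. Its elements are the values of rational expressions in the elements of $\Gamma$.

\begin{theorem}\label{thm:integral}
For every filtered group $\Gamma$, we have $\cD\cap\cO(\Gamma)=\Q\Gamma$.
\end{theorem}

We measure a rational expression by its number of nested inversions, and we keep separate track of the innermost denominators. For $m\geq0$, let $S_m$ be the set of nonzero elements of $\Q\Gamma$ whose support maps injectively to $\Gamma_m$. For $H\leq\Gamma$, define subrings $\cD^m_e(H)\subset\cU(H)$ as follows:
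\begin{itemize}
\item $\cD^m_0(H)$ is generated by $\Q H$ and the inverses of the elements of $S_m\cap\Q H$;
\item $\cD^m_{e+1}(H)$ is generated by $\cD^m_e(H)$ and the inverses of all its nonzero elements.
\end{itemize}
These rings increase with $m$, $e$ and $H$. Each element of $\cD^m_e(H)$ lies in $\cD^m_e(H')$ for some finitely generated $H'\leq H$.

Put $\cD_e=\cD^0_e(\Gamma)$. The set $S_0$ consists of monomials, so $\cD_0=\Q\Gamma$ and $\cD=\bigcup_e\cD_e$. Every nonzero element of $\Q\Gamma$ belongs to some $S_m$, and induction on $e$ gives
\begin{equation}\label{eq:up}
\cD_{e+1}=\bigcup_m\cD^m_e(\Gamma).
\end{equation}
If $H\leq N_m$, then $S_m\cap\Q H$ consists of monomials. Therefore
\begin{equation}\label{eq:down}
\cD^m_e(H)\subset\cD_e\qquad\text{whenever }H\leq N_m.
\end{equation}
So we can remove one level of inversion if we can pass from $\Gamma$ down to $N_m$. We do this one infinite cyclic quotient at a time.

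Let $H\leq\Gamma$, and let $\varphi\colon H\to\Z$ be an epimorphism which factors through $H_n$ for all large $n$. Let $T=\ker\varphi$, and choose $t\in H$ with $\varphi(t)=1$. For large $n$ we have $H_n=T_n\rtimes\langle t\rangle$. Clearing denominators shows that the powers of $t$ are left linearly independent over $\cK(T_n)$. So $\cK(H_n)$ contains the skew Laurent polynomial ring $\cK(T_n)[t^{\pm1}]$, in which $t$ acts on coefficients by conjugation.

It follows that $\cU(H)$ contains the skew Laurent polynomial ring $\cU(T)[t^{\pm1}]$. This is an Ore domain. Let $\mathcal{E}\subset\cU(H)$ be its skew field of fractions. Since $\mathcal{E}$ contains $\Q H$, it contains every $\cD^m_e(H)$. The inclusion of $\cU(T)[t^{\pm1}]$ in the skew field of Laurent series extends to an embedding
\[
\mathcal{E}\hookrightarrow\cU(T)((t)).
\]
We call the image of an element its \emph{expansion}.

\begin{lemma}\label{lem:coeff}
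The expansion of an element of $\cD^m_e(H)$ has all its coefficients in $\cD^m_e(T)$.
\end{lemma}

\begin{proof}
Conjugation by $t$ preserves $T$ and $S_m$, and hence preserves $\cD^m_e(T)$. So the Laurent series with coefficients in $\cD^m_e(T)$ form a ring. By the geometric series, an element of this ring is invertible in it if its lowest coefficient is a unit of $\cD^m_e(T)$.

Let $c=\sum c_it^i$ be an element of $S_m\cap\Q H$, with $c_i\in\Q T$. The support of each $c_i$ is a translate of a subset of the support of $c$. So the lowest coefficient lies in $S_m\cap\Q T$, and is a unit of $\cD^m_0(T)$. This proves the lemma for $e=0$.

Suppose that the lemma holds for $e$. A nonzero element of $\cD^m_e(H)$ then has an expansion over $\cD^m_e(T)$, and its lowest coefficient is a unit of $\cD^m_{e+1}(T)$. Its inverse therefore has an expansion over $\cD^m_{e+1}(T)$. This proves the lemma for $e+1$.
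\end{proof}

\begin{lemma}\label{lem:finite}
If $r\in\mathcal{E}\cap\cO(\Gamma)$, then the expansion of $r$ is finite and has its coefficients in $\cO(T)$.
\end{lemma}

\begin{proof}
Write $pr=q$ with $p,q\in\cU(T)[t^{\pm1}]$ and $p\neq0$. Choose $\ell$ so that all exponents of $t$ in $p$ and $q$ lie in $[-\ell,\ell]$. Represent $p$ and $q$ by sequences of polynomials $p_n,q_n\in\cK(T_n)[t^{\pm1}]$ with exponents in the same range. By \eqref{eq:sub}, we may represent $r$ by a sequence of elements $r_n\in\Q H_n$. For large $n$ these are Laurent polynomials over $\Q T_n$.

For almost all $n$ we have $p_n\neq0$ and $p_nr_n=q_n$. Highest exponents add under multiplication, and so do lowest exponents. Hence, for almost all $n$, the exponents of $r_n$ lie in $[-2\ell,2\ell]$. It follows that $r=\sum_{|i|\leq2\ell}a_it^i$ with $a_i\in\cO(T)$, and this Laurent polynomial is its own expansion.
\end{proof}

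\begin{proof}[Proof of Theorem \ref{thm:integral}]
We show by induction on $e$ that $\cD_e\cap\cO(\Gamma)=\Q\Gamma$. This is clear for $e=0$. Assume that it holds for $e$. By \eqref{eq:up}, it is enough to fix $m$ and prove that
\begin{equation}\label{eq:claim}
\cD^m_e(H)\cap\cO(\Gamma)\subset\Q\Gamma
\end{equation}
for every finitely generated subgroup $H\leq\Gamma$.

Let $j$ be the largest index such that $j\leq m$ and $H\leq N_j$. If $j=m$, then \eqref{eq:claim} follows from \eqref{eq:down} and the assumption on $e$. If $j<m$, the image of $H$ in $N_j/N_{j+1}$ is nontrivial, finitely generated, torsion-free and abelian. So it is isomorphic to $\Z^b$ with $b\geq1$. We prove \eqref{eq:claim} by a second induction, on the pair $(m-j,b)$ in lexicographic order.

Let $\varphi\colon H\to\Z^b\to\Z$ be the projection to the first coordinate. It factors through $H_n$ for $n>j$. Define $T$ and $t$ as above, and let $r\in\cD^m_e(H)\cap\cO(\Gamma)$. By Lemmas \ref{lem:coeff} and \ref{lem:finite}, the element $r$ is a finite sum
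\[
r=\sum_i a_it^i,\qquad a_i\in\cD^m_e(T)\cap\cO(\Gamma).
\]
Choose a finitely generated subgroup $H'\leq T$ such that all the $a_i$ lie in $\cD^m_e(H')$. The image of $H'$ in $N_j/N_{j+1}$ has rank less than $b$. If this image is nontrivial, then $H'$ has the same value of $j$ and a smaller value of $b$. If it is trivial, then $H'$ has a larger value of $j$. In both cases \eqref{eq:claim} holds for $H'$. So each $a_i$ lies in $\Q\Gamma$, and hence so does $r$.
\end{proof}

\begin{lemma}\label{lem:rows}
Let $\Gamma$ be filtered, and let $A$ be a finite matrix over $\Q\Gamma$ such that $\varepsilon(A)$ has linearly independent rows. Let $z$ be a row vector over $\Q\Gamma$. If the image of $z$ lies in the row span of $A$ over $\Q\Gamma_n$ for every $n$, then $z$ lies in the row span of $A$ over $\Q\Gamma$.
\end{lemma}

\begin{proof}
By hypothesis, the equation $rA=z$ has a solution $r$ with entries in $\cO(\Gamma)$. By Proposition \ref{prop:strebel}, the rows of $A$ are independent over every $\cK(\Gamma_n)$, and hence over $\cU(\Gamma)$. So $r$ is the only solution over $\cU(\Gamma)$.

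A finite linear system over a skew field which has a solution over a larger skew field already has one over the smaller, by Gaussian elimination. Thus the entries of $r$ lie in $\cD$. By Theorem \ref{thm:integral} they lie in $\Q\Gamma$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}. The remaining lemma is a duality argument of the kind introduced in \cite{COT1,CT}. It says that a solution which kills everything that the ribbon disk kills can kill nothing else.

\begin{lemma}\label{lem:inject}
Let $V$ be a ribbon disk exterior for $R$, with group $\pi$. Let $K$ be an infection of $R$ along $(\eta_1,\dots,\eta_k)$, and let $W$ be a $d$-solution for $K$, with group $\Lambda$, where $d$ is finite. Suppose that the map induced by inclusion factors as
\[
\pi_1(M_K)\xrightarrow{f_*}\pi_1(M_R)\longrightarrow\pi\xrightarrow{\psi}\Lambda/\Lambda_r^{(d+1)},
\]
with $\psi(\eta_i)=1$ for all $i$. Then $\ker\psi=\pi^{(d+1)}$.
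\end{lemma}

\begin{proof}
For $1\leq j\leq d+1$, the homomorphism $\psi$ induces $\psi_j\colon\pi/\pi^{(j)}\to\Lambda/\Lambda_r^{(j)}$. We show by induction that $\psi_j$ is injective. The map $\psi_1$ is an isomorphism of infinite cyclic groups.

Suppose that $\psi_j$ is injective, with $j\leq d$. Let $\cR=\Q[\Lambda/\Lambda_r^{(j)}]$, and let $\cK$ be its skew field of fractions. We have compatible coefficient systems in $\cR$ on $W$, $M_K$, $M_R$ and $V$. The system is trivial on each $E(J_i)$. By the Mayer--Vietoris sequence, $f$ is an isomorphism on homology with coefficients in $\cR$. As $f$ has degree one, it preserves the Blanchfield form. We use it to identify
\[
\mathcal{A}=H_1(M_K;\cR)=H_1(M_R;\cR).
\]
Let $P_W$ and $P_V$ be the kernels of the maps from $\mathcal{A}$ to $H_1(W;\cR)$ and to $H_1(V;\cR)$.

A loop $\gamma$ in $M_R$ which maps into $\pi^{(j)}$ has a class $[\gamma]\in\mathcal{A}$. Since $H_1(W;\cR)=H_1(\Lambda_r^{(j)};\Q)$, we have
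\begin{equation}\label{eq:PW}
[\gamma]\in P_W\iff\psi_{j+1}(\gamma)=1.
\end{equation}
Since $\psi_j$ is injective, $\cR$ is a free module over $\Q[\pi/\pi^{(j)}]$. So the homology groups of $M_R$ and $V$ over $\cR$ are obtained from those over $\Z[\pi/\pi^{(j)}]$ by extension of scalars. This has two consequences. First, $P_V$ is generated by the classes of the loops in $\ker(\pi_1(M_R)\to\pi)$, so $P_V\subset P_W$ by \eqref{eq:PW}. Second, because $\pi^{(j)}/\pi^{(j+1)}$ is torsion-free by Theorem \ref{thm:main},
\begin{equation}\label{eq:PV}
[\gamma]\in P_V\iff\gamma\text{ maps into }\pi^{(j+1)}.
\end{equation}
By \eqref{eq:PW} and \eqref{eq:PV}, it remains to show that $P_W\subset P_V$.

Let $x\in\mathcal{A}\smallsetminus P_V$. Replace $V$ by a homotopy equivalent finite $2$-complex, and let $A$ be its second boundary matrix over $\cR$. By Proposition \ref{prop:strebel}, $A$ has independent rows over $\cK$, so $H_2(V;\cK)=0$. Also $H_0(V;\cK)=0$ and $\chi(V)=0$, so $H_1(V;\cK)=0$. A cycle $z$ representing the image of $x$ can therefore be written as $z=rA$ with $r$ a vector over $\cK$. Since $x\notin P_V$, some entry $r_i$ is not in $\cR$.

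Choose a column vector $u$ over $\cK$ such that $Au$ is the $i$th standard basis vector. Modulo $\cR$, the vector $u$ defines a class in $H^1(V;\cK/\cR)$. Its value on $z$ is $zu=r_i$, which is nonzero in $\cK/\cR$. The restriction of this class to $M_R$ is $u_y$ for some $y\in\mathcal{A}$, and $\bl(y,x)\neq0$.

The element $y$ is Poincar\'e dual to the restriction of a class in $H^2(V;\cR)$, namely the Bockstein of $u$. So $y$ is the boundary of a class in $H_2(V,M_R;\cR)$. Thus $y\in P_V\subset P_W$. By Proposition \ref{prop:iso}, $x\notin P_W$.
\end{proof}

This completes the proof of Theorem \ref{thm:infect}.

\section{Example: The Square Knot}\label{sec:example}

For any knot $L$, the sum $L\#-L$ has a ribbon disk whose exterior is $E(L)\times[0,1]$. Take $L$ to be the trefoil, so that $R=L\#-L$ is the square knot. Then $\pi$ is the trefoil group, and $\pi^{(1)}$ is free of rank two. Hence $\pi^{(d)}\neq\pi^{(d+1)}$ for every finite $d$, and $\pi^{(\omega)}=1$.

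Fix one knot $J$ with Arf invariant zero and $\rho_0(J)>C_R$, for instance a sum of a large even number of trefoils of the appropriate handedness. Let $c_1,\dots,c_k$ be the band circles, and put
\[
R'=R(c_1,\dots,c_k;J,\dots,J).
\]
This only ties $J$ into each band, so $R'$ is again a ribbon knot.

For each $d\geq1$, choose an element of $\pi^{(d)}\smallsetminus\pi^{(d+1)}$ and represent it by a curve $\gamma_d$ in $E(L)\subset S^3\smallsetminus R$. After crossing changes of $\gamma_d$ with itself and with the $c_i$, the link $(c_1,\dots,c_k,\gamma_d)$ is trivial. It is then a full infecting link whose least depth is $d$. Theorem \ref{thm:infect} gives the following.

\begin{proposition}
With $R'$ and $J$ fixed as above, $R'(\gamma_d;J)$ lies in $\F_d$ but not in $\F_{d.5}$, for every $d\geq1$.
\end{proposition}

So one ribbon knot and one companion reach every positive integer level of the filtration as a single curve varies. The constructions of \cite{CT,CoK} also start from a fixed knot, but use a collection of curves at each level. For $d\geq2$ the curves $\gamma_d$ vanish in the Alexander module, so the self-linking criterion of \cite{F} does not separate them.

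To see essential curves of infinite depth, replace $L$ by $L\#L_0$, where $L_0$ is a nontrivial knot with trivial Alexander polynomial. The kernel of the map from the new group $\pi$ to the trefoil group is the normal closure of the perfect group $\pi_1(E(L_0))^{(1)}$. This kernel is perfect and the quotient is residually solvable, so the kernel equals $\pi^{(\omega)}$. Here perfectness can be read off from the connected sum. Corollary \ref{cor:knot} says that it holds for every knot, including those for which we have no description of $\pi^{(\omega)}$.

\section{When the Second Homology Does Not Vanish}\label{sec:general}

The exterior of an arbitrary slice disk need not have the homotopy type of a $2$-complex, and Example \ref{ex:A5} shows that Theorem \ref{thm:main} fails for general finite complexes. However, duality arguments such as Lemma \ref{lem:inject} detect curves by evaluating cohomology classes with coefficients in $\cK/\cR$. For every finite complex, the corresponding classes at stage $\omega$ detect nothing.

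\begin{proposition}\label{prop:general}
Let $Y$ be a finite connected complex with fundamental group $G$. Let $\Gamma=G/G_r^{(\omega)}$, filtered by the rational derived series, and let $\cD$ be as in Section \ref{sec:lemmas}. Then every class in $H^1(Y;\cD/\Q\Gamma)$ evaluates to zero on $H_1(Y;\Q\Gamma)=H_1(G_r^{(\omega)};\Q)$.
\end{proposition}

\begin{proof}
Let $A$ be the second boundary matrix over $\Q\Gamma$. The class is represented by a column vector $u$ over $\cD$ such that $Au$ has entries in $\Q\Gamma$. Let $z$ be a $1$-cycle. Since $G_r^{(\omega)}\subset G_r^{(n+1)}$, the cycle $z$ becomes a boundary over each $\Q\Gamma_n$. So $z=rA$ for a vector $r$ over $\cO(\Gamma)$. Then $zu=r(Au)$ lies in $\cD\cap\cO(\Gamma)$, which is $\Q\Gamma$ by Theorem \ref{thm:integral}.
\end{proof}

The same theorem has a consequence for link groups. Baumslag \cite{B} found residually nilpotent groups which receive a map from a free group inducing isomorphisms on all lower central quotients, and which are not free. Among finitely presented groups, the derived series has no such examples.

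\begin{theorem}\label{thm:free}
Let $F$ be a free group of finite rank and let $G$ be finitely presented. Suppose that a homomorphism $F\to G$ induces isomorphisms $F/F^{(n)}\cong G/G^{(n)}$ for all finite $n$. Then it induces an isomorphism $F\cong G/G^{(\omega)}$.
\end{theorem}

\begin{proof}
The group $\Gamma=G/G^{(\omega)}$ is filtered, with $\Gamma_n=G/G^{(n)}$. Since $F^{(\omega)}=1$, we may regard $F$ as a subgroup of $\Gamma$. Choose a finite presentation of $G$ whose generators include the images of a basis $x_1,\dots,x_m$ of $F$. Let $Y$ be its complex, let $A$ be the second boundary matrix over $\Q\Gamma$, and let $e_y$ denote the $1$-cell of a generator $y$.

The cokernel of $A$ over $\Q\Gamma_n$ is $H_1(Y,*;\Q\Gamma_n)$. It is an extension of the augmentation ideal of $\Q\Gamma_n$ by $(G^{(n)}/G^{(n+1)})\otimes\Q$. Comparing this with the same extension for $F$, the five lemma shows that the cokernel is free on $e_{x_1},\dots,e_{x_m}$. So for any generator $y$, the equation
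\[
e_y=\sum_ir_ie_{x_i}+vA
\]
has a solution $(r_1,\dots,r_m,v)$ over $\cO(\Gamma)$. Moreover, the entries $r_i$ are the same in every solution over $\cU(\Gamma)$. By Gaussian elimination there is a solution over $\cD$. Hence $r_i\in\cD\cap\cO(\Gamma)=\Q\Gamma$.

Applying the first boundary map gives $y-1=\sum_ir_i(x_i-1)$ in $\Q\Gamma$. The right side annihilates the coset $F$ in the permutation module $\Q[\Gamma/F]$. Therefore $y\in F$, and so $\Gamma=F$.
\end{proof}

In particular, suppose that the meridians of a link satisfy the hypothesis of Theorem \ref{thm:free}. Then the link group maps onto a free group, taking the meridians to a basis. By \cite{G}, the link is a boundary link.

\end{document}
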